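\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{remark}{Remark}
\newtheorem*{thm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tr}{\mathsf T}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Julia sets and gaps for hyperbolic surfaces]{Julia sets and prescribed gaps in the spectrum of hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58J50; Secondary 11F72, 28A80, 05C50}
\keywords{Hyperbolic surface, Laplacian, gaps, spectral decimation, Julia set}

\begin{abstract}
Koll\'ar and Sarnak showed that every point of $[-3,3)$ lies in a common spectral gap of infinitely many cubic graphs. We prove the corresponding statement for hyperbolic surfaces. For any finite set of positive numbers there are closed hyperbolic surfaces of arbitrarily large genus whose spectra all avoid one neighborhood of this set. Their spectra can also be confined to a closed set that has arbitrarily small measure in a given bounded interval. In addition we construct a hyperbolic surface of bounded geometry with infinitely many gaps. The proofs treat a pair of pants as a fully symmetric cell for spectral decimation, and the gaps come from a totally disconnected Julia set.
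\end{abstract}
\maketitle

\section{Introduction}

A set of energies is \emph{gapped} by a family of finite graphs, or of closed manifolds, of unbounded size if some neighborhood of the set contains no eigenvalue of any member of the family. Koll\'ar and Sarnak \cite{KS} proved that every point of $[-3,3)$ can be gapped by cubic graphs, and Mim \cite{Mim} recently extended this to expanders of any degree. Sarnak \cite{Sa} has proposed the study of such gaps for locally uniform geometries in general. In this paper we determine which points can be gapped by closed hyperbolic surfaces.

For surfaces the bottom of the spectrum is well understood. Any compact subset of $(0,\frac14)$ can be gapped, either by pinching a pants decomposition \cite{Bus,OR} or by the surfaces of Hide and Magee \cite{HM}. Above $\frac14$ the usual constructions work against gaps. The eigenvalues become dense in $[\frac14,\infty)$ if the surfaces converge locally to the hyperbolic plane \cite{ABB}, and also if a geodesic is pinched \cite{Hej,Ji,Wo}. In variable curvature, Post \cite{Po} and Schoen and Tran \cite{ST} produced any finite number of gaps on coverings, and Lott \cite{Lo} produced infinitely many on a surface of finite area. We know of no earlier result that places a gap at a prescribed energy above $\frac14$ in constant curvature.

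Our first theorem shows that no positive energy is an exception. Lebesgue measure is denoted by $|\cdot|$.

\begin{theorem}\label{thm1}
Let $F\subset(0,\infty)$ be finite and let $\Lambda,\varepsilon>0$. There is a closed set $\Sigma\subset[0,\infty)$ with
\[
\Sigma\cap F=\varnothing,\qquad |\Sigma\cap[0,\Lambda]|<\varepsilon,
\]
which contains the spectra of a sequence of closed hyperbolic surfaces whose genus tends to infinity. The injectivity radii and the first positive eigenvalues of these surfaces are bounded away from zero.
\end{theorem}

The method comes from analysis on fractals. If the symmetries of a cell act doubly transitively on its boundary points, then the response of the cell is described by two scalars. The spectrum of a space built from such cells is then obtained from that of the underlying graph through one scalar function. This is spectral decimation \cite{MT}. Hare, Steinhurst, Teplyaev and Zhou \cite{HSTZ} showed that, on fully symmetric finitely ramified fractals with regular harmonic structure, gaps of a fixed ratio occur at all scales exactly when the Julia set of the decimation function is totally disconnected.

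We use this idea twice. A pair of pants with three short equal boundary geodesics behaves asymptotically as a fully symmetric cell, and this gives a decimation function for surfaces (Theorem~\ref{thm3}). We apply that function to graphs whose spectra lie near a Julia set of measure zero. The gaps at all scales of \cite{HSTZ} also survive on the surface.

\begin{theorem}\label{thm2}
There is a complete noncompact hyperbolic surface $S$ of positive injectivity radius with the following properties. Its spectrum is purely essential, has $0$ as a non-isolated point, and misses a sequence of intervals $(a_j,b_j)$ with $b_j\to0$ and $b_j/a_j\ge 6/5$. Given $F,\Lambda,\varepsilon$, one can choose $S$ with spectrum in a set $\Sigma$ as in Theorem~\ref{thm1}.
\end{theorem}

Several ingredients have earlier sources. The truncation of cubic graphs and its Julia set were used for gap sets in \cite{KS}. The comparison of small eigenvalues with graph eigenvalues goes back to \cite{CC,Bur}. Convergence of eigenfunctions to Eisenstein series and cusp forms is studied in \cite{Hej,Ji,Wo}, and scattering matrices describe thin Euclidean networks in \cite{MV,Gr}. The leading change in the hyperbolic metric when a cusp is opened is computed in \cite{OW}. We need estimates that are uniform in the genus, so we prove them here. We also have to deal with energies that are eigenvalues of cusp forms for $\Gamma(2)$, where the scattering matrix does not control the eigenfunction. This is done in Lemma~\ref{lem:cusp}.

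\section{Preliminary background}

All Laplacians are non-negative, and the eigenvalues of a closed surface are written $0=\lambda_0<\lambda_1\le\cdots$. Cubic graphs are connected and may have loops and multiple edges. The adjacency spectrum of $X$ is denoted by $\sigma(X)$.

\subsection{Spectral decimation for cubic graphs}
Let $X$ be a finite cubic graph and let $H_X$ be the Euclidean space of real functions on its half-edges. Let $\Pi$ be the operator that averages over the three half-edges at each vertex, and let $\iota$ exchange the two halves of each edge.

\begin{lemma}\label{lem:blocks}
The space $H_X$ is an orthogonal sum of subspaces of the following types, each invariant under $\Pi$ and $\iota$:
\begin{enumerate}
\item planes with an orthonormal basis in which
\[
\Pi=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
\iota=\begin{pmatrix}\cos2a&\sin2a\\ \sin2a&-\cos2a\end{pmatrix},
\]
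where $\theta=3\cos2a\in\sigma(X)$;
\item lines on which $\Pi=1$ and $\iota=\theta/3$, where $\theta\in\sigma(X)\cap\{\pm3\}$;
\item lines on which $\Pi=0$ and $\iota=\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The range of $\Pi$ is the space of functions on the vertices, and $3\Pi\iota$ acts on it as the adjacency matrix. As $\xi$ runs over an orthonormal eigenbasis, the spans of $\xi,\iota\xi$ are invariant and mutually orthogonal, and they are of type (1) or (2). Their orthogonal complement is invariant and lies in $\ker\Pi$.
\end{proof}

The \emph{truncation} $\Tr X$ is obtained by replacing each vertex of $X$ with a triangle. Its vertices are the half-edges of $X$, and its adjacency matrix is $3\Pi-1+\iota$. On a plane of type (1) this matrix has trace $1$ and determinant $-3-\theta$. On the lines of type (2) and (3) it equals $3,1$ and $0,-2$ respectively. Hence
\begin{equation}\label{e:dec}
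\sigma(\Tr X)\subset R^{-1}(\sigma(X))\cup\{0,-2\},\qquad R(z)=z^2-z-3 .
\end{equation}

\subsection{The Julia set}
Put $K_0=[-3,3]$ and $K_{m+1}=R^{-1}(K_m)\cup\{0,-2\}$. By \eqref{e:dec} we have $\sigma(\Tr^mX)\subset K_m$ for every $X$. Let
\[
\phi(\kappa)=\tfrac12\big(5-\sqrt{25-4\kappa}\big),\qquad \alpha_j=\phi^j(2),\qquad\beta_j=\phi^j(3),
\]
where $\phi^j$ is the $j$-th iterate. The next lemma is the argument of \cite{HSTZ} for this particular $R$.

\begin{lemma}\label{lem:julia}
The compact sets $K_m$ decrease to a set $K_\infty$ of measure zero. Moreover $\beta_j\to0$, $\beta_j/\alpha_j\ge3/2$, and $3-\kappa\notin K_m$ whenever $\alpha_j<\kappa<\beta_j$ and $j<m$.
\end{lemma}

\begin{proof}
We have $K_1=[-2,0]\cup[1,3]\subset K_0$, so the sets decrease. A point of $K_\infty$ either has an iterate in $\{0,-2\}$ or has a bounded orbit. There are countably many points of the first kind. Points outside $I=[-2,3]$ escape to infinity, so the points of the second kind form the Julia set $\bigcap_nR^{-n}(I)$. The set $R^{-1}(I)$ consists of two disjoint subintervals of $I$ on which $|R'|\ge\sqrt5$. Therefore $|R^{-n}(I)|\le5(2/\sqrt5)^n$, and $|K_\infty|=0$.

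The set $K_1$ misses $(0,1)$, which is the last claim for $j=0$. The general case follows by induction, since $R(3-\phi(\kappa))=3-\kappa$ and $3-\phi(\kappa)>2$ for $0<\kappa\le3$. Finally, $\phi(\kappa)/\kappa=1/(5-\phi(\kappa))$ is increasing and at most $\frac14$ on $(0,3]$.
\end{proof}

\subsection{Pants and small eigenvalues}
Let $P_\ell$ be the hyperbolic pair of pants whose three boundary geodesics have length $\ell$. For a cubic graph $X$, take one copy $P_v$ of $P_\ell$ for each vertex $v$ and glue the copies along the edges of $X$. We write $S_\ell(X)$ for any oriented surface obtained in this way. The twists are arbitrary, and none of our estimates depends on them. If $X$ has $N$ vertices, the genus is $1+N/2$.

Throughout, $\ell$ is small. By the collar theorem \cite[Chapter~4]{Bus}, the systole of $S_\ell(X)$ is $\ell$, and the gluing geodesics have disjoint collars with metric
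\[
dt^2+\ell^2\cosh^2t\,dx^2,\qquad x\in\R/\Z,\qquad \ell\cosh t\le1 .
\]
Thus $\ell\cosh t$ is the length of the circle with coordinate $t$.

\begin{lemma}\label{lem:small}
For every sufficiently small $\ell$ there is $\mu(\ell)>\frac14$ with the following property. Let $X$ have $N$ vertices, and let $\kappa_0\le\dots\le\kappa_{N-1}$ be the numbers $3-\theta$, $\theta\in\sigma(X)$, listed with multiplicity. Then the eigenvalues of $S_\ell(X)$ satisfy $\lambda_N\ge\mu(\ell)$ and
\[
0.9\,\frac{\ell\kappa_i}{2\pi^2}\le\lambda_i\le1.1\,\frac{\ell\kappa_i}{2\pi^2},\qquad 0\le i<N .
\]
\end{lemma}

\begin{proof}
Let $\mu(\ell)$ be the first positive Neumann eigenvalue of $P_\ell$. The test function $\min(1,\operatorname{dist}(\cdot,\partial P_\ell))$ shows that the first Dirichlet eigenvalue is $O(\ell)$. The spectrum of the double of $P_\ell$ is the union of the Neumann and Dirichlet spectra. The double has genus two, so it has $\lambda_2>\frac14$ by the theorem of Otal and Rosas \cite{OR}. Hence $\mu(\ell)>\frac14$. Neumann bracketing gives $\lambda_N\ge\mu(\ell)$.

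Call the part of a collar where $\ell\cosh t\le\sqrt\ell$ its \emph{neck}. It has area $O(\sqrt\ell)$. Given a function $a$ on the vertices, let $u=a_v$ on $P_v$ outside the necks, and interpolate across each neck by a harmonic function of $t$. Since $\int_\R dt/\cosh t=\pi$,
\[
\|\nabla u\|^2=(1+o(1))\frac\ell\pi\sum_{\text{edges}}(a_v-a_w)^2,\qquad \|u\|^2\ge(2\pi-o(1))\|a\|^2 .
\]
Here $o(1)$ refers to $\ell\to0$ and does not depend on $X$. The upper bound follows by min-max.

Conversely, let $u$ be any smooth function. Let $a_v$ be its mean on $P_v$ and $\mathcal E_v$ its energy there. Then $\int_{P_v}(u-a_v)^2\le4\mathcal E_v$. In particular, in each half-collar of $P_v$ the mean of $u$ on some circle of length between $\frac12$ and $1$ is within $C\mathcal E_v^{1/2}$ of $a_v$. The squared difference of the means on two circles is at most $\int dt/(\ell\cosh t)$ times the energy between them. So the mean at the end of the neck is within $C\ell^{-1/4}\mathcal E_v^{1/2}$ of $a_v$, and Minkowski's inequality gives
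\[
\Big(\sum_{\text{edges}}(a_v-a_w)^2\Big)^{1/2}\le\big((\pi/\ell)^{1/2}+C\ell^{-1/4}\big)\|\nabla u\| .
\]
We also have $\|u\|^2\le2\pi\|a\|^2+4\|\nabla u\|^2$. Choose $u\ne0$ in the span of the first $i+1$ eigenfunctions, with $a$ orthogonal to the graph eigenvectors for $\kappa_0,\dots,\kappa_{i-1}$. We obtain $\kappa_i(1-4\lambda_i)\le(1+o(1))2\pi^2\lambda_i/\ell$. Since $\lambda_i=O(\ell)$, this is the lower bound.
\end{proof}

\subsection{The limiting cell}
Let $P_0$ be the thrice punctured sphere $\Gamma(2)\backslash\mathbb H$, with metric $g_0$, area element $dA_0$ and Laplacian $\Delta_0$. Its cusps have disjoint neighborhoods isometric to $\{x+iy:y>1\}/\Z$. We extend the height $y$ to the rest of $P_0$ by the value $1$.

We use the following standard facts \cite[Chapters~3, 4, 6]{Iw}. For $r>0$ there is a unitary $3\times3$ scattering matrix $\Phi(r)$, continuous in $r$. Suppose that $\Delta_0u=(\frac14+r^2)u$ and that the $L^2$ norm of $u$ on $\{y\le Z\}$ grows at most polynomially in $Z$. Then in the $j$-th cusp
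\begin{equation}\label{e:scat}
u=y^{1/2}\big(b_jy^{ir}+b_j'y^{-ir}\big)+O(e^{-\pi y}),\qquad b'=\Phi(r)b,
\end{equation}
and the gradient of the remainder is also $O(e^{-\pi y})$. If $b=0$ and $u\neq0$, then $u$ is a \emph{cusp form}. The eigenvalues of cusp forms make up a discrete set.

The isometries of $P_0$ induce all permutations of the cusps, so $\Phi(r)$ commutes with these permutations. Writing $\Pi$ also for the averaging operator on $\C^3$, we get
\begin{equation}\label{e:sym}
\Phi(r)=e^{-2i\psi_1(r)}\Pi+e^{-2i\psi_2(r)}(1-\Pi)
\end{equation}
with continuous real functions $\psi_1,\psi_2$. This is the counterpart of the scalar form of the Schur complement in \cite[Proposition~2]{HSTZ}.

We compare $P_\ell$ with $P_0$ conformally. For $Y\ge4$ let $g_Y=e^{2w}g_0$ be the complete hyperbolic metric on the domain $D_Y=\{y<Y\}\subset P_0$. By symmetry, the convex core of $D_Y$ is a copy of $P_\ell$, where $\ell=\ell(Y)$ depends continuously on $Y$.

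\begin{lemma}\label{lem:metric}
We have $\pi/Y\le\ell\le6/Y$ and $w\ge0$. Moreover
\[
e^{2w}-1\ge y^2/Y^2\ \text{ where }1<y<Y,\qquad e^{2w}-1\le Cy^2/Y^2\ \text{ where }y\le Y/2 .
\]
For large $Y$ the convex core contains $\{y\le\sqrt Y\}$.
\end{lemma}

\begin{proof}
The Schwarz--Pick lemma gives $w\ge0$. Lift $D_Y$ to $\mathbb H$, with a given cusp at $\infty$ and of width one. The lift is contained in the strip $0<\im z<Y$, whose hyperbolic density is $\pi/(Y\sin(\pi\im z/Y))$. Hence $\ell\ge\pi/Y$, and in the cusp $e^w\ge s/\sin s$ with $s=\pi y/Y$. This gives the lower bound for $e^{2w}-1$.

A point of height $y$ has $g_0$-distance at least $\log(Y/y)$ from the complement of $D_Y$. Comparison with a hyperbolic disc of this radius gives $e^w\le(Y+y)/(Y-y)$. So $e^w\le3$ for $y\le Y/2$, and the horocycle $y=Y/2$ shows that $\ell\le6/Y$.

The curvature equation is $\Delta_0w=1-e^{2w}$, so $(\Delta_0+2)w\le0$. Take a smooth non-negative function equal to $y^2$ for $y\ge2$, and add a large constant. Since $(\Delta_0+2)y^2=0$ in the cusps, the resulting function $W$ satisfies $(\Delta_0+2)W\ge0$. The maximum principle on $\{y\le Y/2\}$ gives $w\le4(\log3)W/Y^2$, which implies the upper bound.

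A boundary geodesic of the core is not contractible in $P_0$ and has $g_0$-length at most $6/Y$. On $\{y\le\sqrt Y\}$ the injectivity radius of $g_0$ is at least $c/\sqrt Y$, so for large $Y$ this set does not meet the boundary of the core. The set is connected and carries the fundamental group, so it lies in the core.
\end{proof}

Every small $\ell$ therefore equals $\ell(Y)$ for some $Y\asymp1/\ell$, and we regard $P_\ell$ as a subset of $P_0$. Put
\[
T=\log(2/\ell).
\]
By Lemma~\ref{lem:metric} and elliptic regularity, $g_Y\to g_0$ smoothly on compact sets as $\ell\to0$. The developing maps and holonomies then converge as well. Thus, for fixed $y>1$, the collar circle $t=T-\log y$, whose length tends to $1/y$, converges smoothly to the horocycle of height $y$.

\section{Spectral decimation above $\frac14$}

In this section the energy $E=\frac14+r^2$ ranges over a fixed compact subset of $(\frac14,\infty)$, and constants depend only on this set. Fix $h\le\frac12$ with $h^{-2}\ge E$ for all these energies.

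Let $u$ be a real eigenfunction of $S_\ell(X)$ with eigenvalue $E$, where $X$ is finite. Let $m_v$ be the $L^2$ norm of $u$ on the \emph{thick part} of $P_v$, obtained by removing the collar circles of length less than $h$. Put
\[
M_v^2=m_v^2+\sum_{w}m_w^2,
\]
where $w$ runs over the other ends of the three half-edges at $v$. Then $\sum M_v^2=4\sum m_v^2$, and this sum is positive by unique continuation.

\subsection{Collars}
Consider a half-edge at $v$ whose other end is $w$, and orient its collar so that $t>0$ in $P_v$. Write $u=(\ell\cosh t)^{-1/2}U(t,x)$. Then $u^2\,dA=U^2\,dt\,dx$, and the Fourier coefficients of $U$ in $x$ satisfy
\begin{equation}\label{e:ode}
-U_n''+\Big(\frac1{4\cosh^2t}+\frac{4\pi^2n^2}{\ell^2\cosh^2t}\Big)U_n=r^2U_n .
\end{equation}
For $n=0$ this equation does not involve $\ell$, and its potential decays exponentially. Hence
\begin{equation}\label{e:A}
U_0(t)=\re(Ae^{-irt})+O(e^{-2t}|A|),\qquad t\ge0,
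\end{equation}
for a unique $A\in\C$. The map from $A$ to the Cauchy data at $t=0$ is a real linear bijection that depends continuously on $r$. We write it as
\begin{equation}\label{e:fg}
f:=U_0(0)=\re(c_1A),\qquad g:=U_0'(0)=\re(c_2A),
\end{equation}
where $c_1(r),c_2(r)\neq0$ are continuous. In this way $f$ and $g$ become elements of $H_X$, with
\begin{equation}\label{e:match}
\iota f=f,\qquad \iota g=-g .
\end{equation}
Let $A_v\in\C^3$ be the vector of the three values of $A$ at $v$.

\begin{lemma}\label{lem:collar}
For small $\ell$ we have $|A_v|\le Cm_v$. Regarding $P_v$ as a subset of $P_0$, we also have
\begin{equation}\label{e:growth}
\int_{\{y\le Z\}}u^2\,dA_0\le C(1+\log Z)M_v^2,\qquad1\le Z\le\sqrt Y .
\end{equation}
\end{lemma}

\begin{proof}
On either side of a collar, the band $h\le\ell\cosh t\le2h$ lies in the thick part and has width at least $\log2$. On the side of $v$ it lies in $t\ge T-C$, so \eqref{e:A} gives $|A|\le Cm_v$.

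Let $N(t)=\sum_{n\neq0}|U_n(t)|^2$. Where $\ell\cosh t\le2h$, the potential in \eqref{e:ode} exceeds $r^2$ for every $n\ne0$, so $N$ is convex there. Each of the two bands contains a point with $N\le(m_v^2+m_w^2)/\log2$. The same bound then holds between these points. Hence $\int_0^1U^2\,dx\le CM_v^2$ on every circle of $P_v$ outside the thick part.

By Lemma~\ref{lem:metric}, the set $\{y\le Z\}$ lies in $P_v$, within $g_Y$-distance $C(1+\log Z)$ of the thick part. Since $g_0\le g_Y$, this proves \eqref{e:growth}.
\end{proof}

\subsection{Limits on one cell}
Consider surfaces $S_{\ell_k}(X_k)$ with $\ell_k\to0$, real eigenfunctions $u_k$ with eigenvalues $E_k=\frac14+r_k^2$, and vertices $v_k$ with $M_{v_k}=1$.

\begin{lemma}\label{lem:limit}
Along a subsequence, $r_k\to r$, the vectors $e^{-ir_kT_k}A_{v_k}$ converge to some $b\in\C^3$, and the restrictions of $u_k$ to $P_{v_k}$ converge smoothly on compact subsets of $P_0$ to a solution of $\Delta_0u=(\frac14+r^2)u$. Moreover:
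\begin{enumerate}
\item $m_{v_k}$ tends to the $L^2$ norm of $u$ on $\{y\le1/h\}$;
\item the vectors $e^{-i\psi_1(r)}\Pi b$ and $e^{-i\psi_2(r)}(1-\Pi)b$ are real;
\item if $b=0$, then $u$ is zero or a cusp form.
\end{enumerate}
\end{lemma}

\begin{proof}
Convergence follows from Lemma~\ref{lem:collar} and interior elliptic estimates. The thick parts converge to $\{y\le1/h\}$, which gives (1). The limit $u$ satisfies the bound \eqref{e:growth} for all $Z$, so \eqref{e:scat} applies to it.

Evaluate \eqref{e:A} at $t=T_k-\log y$ and let $k\to\infty$. The mean of $u$ on the horocycle of height $y$ in the $j$-th cusp is found to be $y^{1/2}\re(b_jy^{ir})$. This gives (3), and also $\bar b=\Phi(r)b$. By \eqref{e:sym}, the last equation is equivalent to (2).
\end{proof}

The next lemma says that opening the cusps moves the eigenvalue of every cusp form by more than $\ell^3$. The reason is that the conformal factor $e^{2w}$ is everywhere at least one.

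\begin{lemma}\label{lem:cusp}
In Lemma~\ref{lem:limit}, suppose that $b=0$ and that $|E_k-\lambda|\le\ell_k^3$ for a fixed $\lambda$. Then $u=0$.
\end{lemma}

\begin{proof}
By \eqref{e:scat}, both $u$ and $\nabla u$ are $O(e^{-\pi y})$. We omit the index $k$ from $Y$ and $w$. By conformal covariance, $\Delta_0u_k=E_ke^{2w}u_k$ on $\{y\le\sqrt Y\}$. Let $\chi=\chi_0(y/\sqrt Y)$, where $0\le\chi_0\le1$ is smooth, equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. The first two derivatives of $\chi$ are bounded in the metric $g_0$, uniformly in $Y$. Integration by parts and \eqref{e:growth} give
\[
\int(E_ke^{2w}-\lambda)\,u_k\,\chi u\,dA_0=\int u_k\,(\Delta_0-\lambda)(\chi u)\,dA_0=O(e^{-\sqrt Y}).
\]
Multiply this by $Y^2$. Since $Y^2|E_k-\lambda|\le Y^2(6/Y)^3\to0$, we obtain
\[
\int Y^2(e^{2w}-1)\,\chi\,u_ku\,dA_0\longrightarrow0 .
\]
On the support of $\chi$ we have $0\le Y^2(e^{2w}-1)\le Cy^2$. The functions $u_k$ converge locally to $u$ and satisfy \eqref{e:growth}, while $u$ decays exponentially. Replacing $u_k$ by $u$ therefore changes the last integral by $o(1)$.

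After this replacement the integrand is non-negative. By Lemma~\ref{lem:metric} it is at least $y^2u^2$ on $\{1<y<\sqrt Y/2\}$. Hence $u$ vanishes in the cusps, and by analyticity it vanishes everywhere.
\end{proof}

\subsection{The decimation function}
For $r>0$, $\omega\in\R$ and $j=1,2$ put
\[
p_j=\re\big(c_1e^{i(\omega+\psi_j)}\big),\qquad q_j=\re\big(c_2e^{i(\omega+\psi_j)}\big),
\]
and define
\[
Q_\pm=q_1p_2\pm p_1q_2,\qquad G(r,\omega,\theta)=p_2q_2\,(3Q_++\theta Q_-).
\]
The function $G$ is continuous, and it has period $\pi$ in $\omega$. Expanding the products shows that
\begin{equation}\label{e:Q}
Q_+-\re\big(c_1c_2e^{i(2\omega+\psi_1+\psi_2)}\big)\quad\text{and}\quad Q_-\quad\text{do not depend on }\omega .
\end{equation}
Thus $-3Q_+/Q_-$ plays the role of the decimation function, and the zeros of $p_2q_2$ play the role of the exceptional set.

\begin{theorem}\label{thm3}
Let $J\subset(\frac14,\infty)$ be a compact set containing no eigenvalue of a cusp form on $P_0$. Let $F\subset(\frac14,\infty)$ be any finite set, and let $\eta>0$. For all sufficiently small $\ell$ the following holds for every finite cubic graph $X$. If $E=\frac14+r^2$ is an eigenvalue of $S_\ell(X)$ such that $E\in J$ or $\operatorname{dist}(E,F)\le\ell^3$, then
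\[
|G(r,rT,\theta)|\le\eta\quad\text{for some }\theta\in\sigma(X).
\]
\end{theorem}

\begin{proof}
Let $u$ be a real eigenfunction for $E$, and evaluate $p_j,q_j$ at $\omega=rT$.

\emph{Step 1:} There is a constant $C$ such that, for small $\ell$,
\begin{equation}\label{e:step1}
m_v\le C|A_v|+\tfrac18M_v\quad\text{for all }v .
\end{equation}
Otherwise there is a sequence as in Lemma~\ref{lem:limit} with $A_{v_k}\to0$ and $m_{v_k}\ge\frac18$. Its limit is nonzero and has $b=0$, so it is a cusp form. Its eigenvalue is not in $J$. Hence $|E_k-\lambda|\le\ell_k^3$ for some $\lambda\in F$ and all large $k$, which contradicts Lemma~\ref{lem:cusp}.

Square \eqref{e:step1}, sum over $v$, and absorb the last term into the left side. By \eqref{e:fg} this gives
\begin{equation}\label{e:mass}
0<\sum_vM_v^2\le C'\big(\|f\|^2+\|g\|^2\big).
\end{equation}

\emph{Step 2:} Define $\rho\in H_X$ by
\[
\rho=\Pi(q_1f-p_1g)+(1-\Pi)(q_2f-p_2g),
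\]
and let $\rho_v\in\R^3$ be its part at $v$. We claim that $|\rho_v|\le o(1)M_v$ as $\ell\to0$, uniformly in $X$, $u$ and $v$. It is enough to show that $\rho_{v_k}\to0$ along the subsequence of Lemma~\ref{lem:limit}. By part (2) of that lemma,
\[
A_{v_k}=e^{i(\omega+\psi_1)}\xi_1+e^{i(\omega+\psi_2)}\xi_2+o(1),\qquad\omega=r_kT_k,
\]
with real vectors satisfying $\Pi\xi_1=\xi_1$ and $\Pi\xi_2=0$. So at $v_k$ we have $f=p_1\xi_1+p_2\xi_2+o(1)$ and $g=q_1\xi_1+q_2\xi_2+o(1)$, and the claim follows. Combining it with \eqref{e:mass}, we get
\begin{equation}\label{e:res}
\|\rho\|\le o(1)\,\|f+g\|,\qquad f+g\ne0 .
\end{equation}
Here we used that $f$ and $g$ are orthogonal, by \eqref{e:match}.

\emph{Step 3:} By \eqref{e:match}, $f$ and $g$ are the projections of $f+g$ onto the two eigenspaces of $\iota$. So $\rho=\mathcal L(f+g)$, where $\mathcal L$ is a polynomial in $\Pi$ and $\iota$. It preserves the subspaces of Lemma~\ref{lem:blocks}.

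On a plane of type (1), use the eigenvectors $(\cos a,\sin a)$ and $(-\sin a,\cos a)$ of $\iota$ as a basis of the domain. The matrix of $\mathcal L$ is
\[
\begin{pmatrix}q_1\cos a&p_1\sin a\\ q_2\sin a&-p_2\cos a\end{pmatrix},
\]
and its determinant is $-\frac16(3Q_++\theta Q_-)$. On a line of type (2), $\mathcal L$ equals $q_1$ if $\theta=3$ and $-p_1$ if $\theta=-3$. In these two cases $3Q_++\theta Q_-$ equals $6q_1p_2$ and $6p_1q_2$ respectively. On a line of type (3), $\mathcal L$ equals $q_2$ or $-p_2$.

The numbers $p_j,q_j$ are bounded. Hence the smallest singular value of $\mathcal L$ is at least $c\min_{\theta\in\sigma(X)}|G(r,rT,\theta)|$, with $c>0$ independent of $X$ and $\ell$. The theorem now follows from \eqref{e:res}.
\end{proof}

\section{Gaps in the spectrum}

We now apply Theorem~\ref{thm3} to graphs with thin spectrum. For a compact set $K\subset[-3,3]$, let $K^\eta$ be its closed $\eta$-neighborhood in $[-3,3]$.

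\begin{proposition}\label{prop}
Let $K\subset[-3,3]$ be compact with $|K|=0$, let $F\subset(0,\infty)$ be finite, and let $\Lambda,\varepsilon>0$. There are $\eta>0$ and arbitrarily small $\ell$ for which the following holds. The closure $\Sigma$ of the union of the spectra of all surfaces $S_\ell(X)$, with $X$ finite and $\sigma(X)\subset K^\eta$, satisfies $\Sigma\cap F=\varnothing$ and $|\Sigma\cap[0,\Lambda]|<\varepsilon$.
\end{proposition}

\begin{proof}
We may assume that $\Lambda>\frac14$. Let $F_+=F\cap(\frac14,\infty)$, and write $\lambda=\frac14+r_\lambda^2$ for $\lambda\in F_+$. Choose a finite union of closed intervals $J\subset(\frac14,\Lambda]$ which contains no eigenvalue of a cusp form and satisfies $|[\frac14,\Lambda]\setminus J|<\varepsilon/3$. For $\eta\ge0$ put
\[
\Omega_\eta=\{(r,\omega):\ |G(r,\omega,\theta)|\le2\eta\text{ for some }\theta\in K^\eta\}.
\]
These sets are closed in $(0,\infty)\times\R$, and they decrease to $\Omega_0$ as $\eta\downarrow0$. Let $d_\eta(r)$ be the proportion of $\omega\in[0,\pi]$ with $(r,\omega)\in\Omega_\eta$.

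We claim that $d_0(r)=0$ for every $r$. The product $p_2q_2$ has finitely many zeros in $[0,\pi]$. At any other $\omega$ with $(r,\omega)\in\Omega_0$, the value $Q_+$ lies in $-\frac13Q_-K$. By \eqref{e:Q}, this is a null set that does not depend on $\omega$, and $Q_+$ is a nonconstant sinusoid in $\omega$. The claim follows. We can therefore fix $\eta>0$ with
\begin{equation}\label{e:eta}
\sum_{\lambda\in F_+}d_\eta(r_\lambda)<1,\qquad\int_Jd_\eta(r)\,dE<\varepsilon/3 .
\end{equation}

The set of $T$ with $(r_\lambda,r_\lambda T)\in\Omega_\eta$ is periodic and has density $d_\eta(r_\lambda)$. By \eqref{e:eta}, there are arbitrarily large $T$ with $(r_\lambda,r_\lambda T)\notin\Omega_\eta$ for all $\lambda\in F_+$. Take $\ell=2e^{-T}$ for a large $T$ of this kind. If $|E-\lambda|\le\ell^3$, then $r$ and $rT$ differ from $r_\lambda$ and $r_\lambda T$ by $O(\ell^3T)$. By uniform continuity, $|G(r,rT,\theta)|>\eta$ for all $\theta\in K^\eta$. Theorem~\ref{thm3} then shows that none of our surfaces has an eigenvalue within $\ell^3$ of $F_+$. By Lemma~\ref{lem:small}, none has an eigenvalue in $(\ell,\mu(\ell))$. For small $\ell$ this interval contains $F\setminus F_+$. Hence $\Sigma\cap F=\varnothing$.

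By Theorem~\ref{thm3} again, all eigenvalues in $J$ lie in the closed set
\[
\Sigma_T=\{E\in J:\ (r,rT)\in\Omega_\eta\}.
\]
If $H(r,\omega)$ is continuous and has period $\pi$ in $\omega$, then the Riemann--Lebesgue lemma gives
\[
\int_JH(r,rT)\,dE\longrightarrow\frac1\pi\int_J\int_0^\pi H(r,\omega)\,d\omega\,dE\qquad(T\to\infty).
\]
Approximating the indicator of $\Omega_\eta$ from above and using \eqref{e:eta}, we find that $|\Sigma_T|<\varepsilon/3$ for large $T$. Apart from finitely many points, $\Sigma\cap[0,\Lambda]$ is contained in
\[
[0,\ell]\ \cup\ \Sigma_T\ \cup\ \big([\tfrac14,\Lambda]\setminus J\big),
\]
which has measure less than $\varepsilon$ for small $\ell$.
\end{proof}

Our main result, Theorem~\ref{thm1}, follows by taking for $K$ the Julia set together with the preimages of the exceptional values.

\begin{thm}
Given $F,\Lambda,\varepsilon$, there is a closed set $\Sigma$, disjoint from $F$ and with $|\Sigma\cap[0,\Lambda]|<\varepsilon$, which contains the spectra of closed hyperbolic surfaces of unbounded genus whose injectivity radii and first positive eigenvalues are bounded below.
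\end{thm}

\begin{proof}
Apply Proposition~\ref{prop} to the null set $K=K_\infty$ of Lemma~\ref{lem:julia}. By compactness, $K_m\subset K^\eta$ for some $m$. So $\Sigma$ contains the spectrum of $S_\ell(\Tr^mX)$ for \emph{every} finite cubic graph $X$. All these surfaces have systole $\ell$.

Let $X$ run through a family of cubic expanders \cite{HLW}. If $z\in(2,3)$ is an eigenvalue of $\Tr X$, then $R(z)<3$ is an eigenvalue of $X$ by \eqref{e:dec}, and $3-R(z)\le5(3-z)$. Thus the graphs $\Tr^mX$ are also expanders. Lemma~\ref{lem:small} now bounds $\lambda_1$ from below.
\end{proof}

For noncompact surfaces we use the following observation. Let $S$ be complete, let $\Sigma'$ be a closed set, and suppose that every compact subset of $S$ has a neighborhood that embeds isometrically in a closed surface with spectrum in $\Sigma'$. Then
\begin{equation}\label{e:weyl}
\sigma(\Delta_S)\subset\Sigma'.
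\end{equation}
Indeed, the Laplacian of $S$ is essentially self-adjoint on compactly supported functions. Every point of its spectrum therefore has compactly supported approximate eigenfunctions, and these can be transplanted. We can now prove Theorem~\ref{thm2}.

\begin{thm}
There is a complete noncompact hyperbolic surface of positive injectivity radius whose spectrum is purely essential, lies in $\Sigma$, accumulates at $0$, and misses intervals $(a_j,b_j)$ with $b_j\to0$ and $b_j/a_j\ge6/5$.
\end{thm}

\begin{proof}
Take $\ell$ and $\Sigma$ from the previous proof. Let $C_0=P_\ell$. Form $C_{n+1}$ by gluing three copies of $C_n$ in a triangle, so that each copy keeps one free boundary geodesic. The graph underlying $C_n$ is the $n$-fold truncation of one vertex with three half-edges. Identify $C_n$ with one of its three copies in $C_{n+1}$, chosen so that the boundary geodesic which stayed free at the previous step is now glued. The union $S=\bigcup C_n$ is a complete surface without boundary, and it has systole $\ell$.

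Every compact subset of $S$ lies in the interior of $C_n$ for all large $n$, and $C_n$ embeds in a closed surface $S_\ell(\Tr^nX)$, where $X$ is the tetrahedron graph. For large $n$ this closed surface has spectrum in $\Sigma$. By Lemmas~\ref{lem:julia} and~\ref{lem:small}, for $j<n$ it has no eigenvalue between
\[
a_j=1.1\,\frac{\ell\alpha_j}{2\pi^2}\qquad\text{and}\qquad b_j=0.9\,\frac{\ell\beta_j}{2\pi^2}.
\]
We have $b_j\to0$ and $b_j/a_j\ge\frac{0.9}{1.1}\cdot\frac32>\frac65$. By \eqref{e:weyl}, the spectrum of $S$ lies in $\Sigma$ and misses all these intervals.

The surface $S$ contains infinitely many disjoint copies of each $C_n$, so its spectrum is purely essential. The function $\min(1,\operatorname{dist}(\cdot,\partial C_n))$ on $C_n$ has Rayleigh quotient $O(3^{-n})$, so $0$ belongs to the spectrum. Since $S$ has infinite area, $0$ is not an eigenvalue, and hence it is not isolated.
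\end{proof}

We close with two consequences. The first gives periodic surfaces with gaps as in \cite{Po,ST}, but in constant curvature and at prescribed energies.

\begin{corollary}
Given $F,\Lambda,\varepsilon$, some closed hyperbolic surface has an infinite cyclic covering whose spectrum misses $F$ and has measure less than $\varepsilon$ in $[0,\Lambda]$.
\end{corollary}

\begin{proof}
Take $\ell,m,\Sigma$ from the proof of Theorem~\ref{thm1}. An infinite cyclic covering of a finite cubic graph $X$ induces one of $S_\ell(\Tr^mX)$. Each of its compact subsets embeds in a finite cyclic covering, which has the form $S_\ell(\Tr^mX')$. Now apply \eqref{e:weyl}.
\end{proof}

\begin{corollary}
For every genus $\gamma\ge2$ and every $\lambda>0$, the hyperbolic surfaces that do not have $\lambda$ as an eigenvalue form an open dense subset of Teichm\"uller space.
\end{corollary}

\begin{proof}
The set is open because eigenvalues are continuous. Let $X$ be a cubic graph with $2\gamma-2$ vertices. Proposition~\ref{prop} with $K=\sigma(X)$ and $F=\{\lambda\}$ shows that the set contains some surface $S_0$. Join $S_0$ to any other surface by a real analytic path. Along such a path the eigenvalues can be arranged into countably many real analytic functions \cite[Section~14.9]{Bus}. None of these functions equals $\lambda$ at $S_0$. So $\lambda$ is an eigenvalue at no more than countably many points of the path.
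\end{proof}

\begin{remark}
The length $\ell$ and the widths of the gaps in Theorem~\ref{thm1} depend on $F$, $\Lambda$ and $\varepsilon$, and our compactness arguments give no estimates for them. For a fixed $\ell$, the nonconstant Fourier modes also cross the collars at high energies, and Theorem~\ref{thm3} gives no information there. For this reason we do not prove the following statements.
\end{remark}

\begin{conjecture}
Some complete hyperbolic surface has nowhere dense spectrum.
\end{conjecture}

\begin{conjecture}
Every positive number can be gapped by arithmetic hyperbolic surfaces.
\end{conjecture}

\end{document}
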